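\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\def\bN{\mathbb{N}}
\def\bZ{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\Qt{\widetilde{Q}}
\def\up{{\uparrow}}
\def\dn{{\downarrow}}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\rKdim}{r.Kdim}
\DeclareMathOperator{\lKdim}{l.Kdim}
\DeclareMathOperator{\gldim}{gl.dim}

\title{Threads and the Krull Dimension of Noetherian Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We insert well-ordered threads into the loop of a discrete valuation ring and intersect the resulting matrix rings with a free skew field. For any two nonzero countable ordinals $\alpha$ and $\beta$, this gives a simple noetherian domain of global dimension at most two with right Krull dimension $\alpha$ and left Krull dimension $\beta$. Thus the Krull dimension of a noetherian ring is not left--right symmetric, and it is not bounded by the global dimension.
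\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We fix a field $k$, and call a ring noetherian if it is both left and right noetherian. Such a ring $R$ has a right Krull dimension $\rKdim R$ and a left Krull dimension $\lKdim R$, which measure how far it is from being artinian on either side.

Whether these two ordinals always agree is one of the test problems for noetherian rings collected by Goodearl and Warfield \cite[Appendix]{GW} (see also \cite[Section 6.4]{MR}). A second problem on the same list asks whether the Krull dimension is at most the global dimension when the latter is finite.

In this paper, we answer both questions in the negative. The following theorem is our main result; the proof is in Section \ref{section:Domains}.

\begin{maintheorem}\label{theorem:Main}
Let $\alpha$ and $\beta$ be ordinals with $1 \leq \alpha, \beta \leq \omega_1$. There is a $k$-algebra $\Lambda$ which is a simple noetherian domain and satisfies
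$$\rKdim \Lambda = \alpha, \qquad \lKdim \Lambda = \beta, \qquad \gldim \Lambda \leq 2.$$
If $k$, $\alpha$, and $\beta$ are countable, then $\Lambda$ can be chosen countable.
\end{maintheorem}

This determines all pairs of Krull dimensions of countable noetherian rings (Corollary \ref{corollary:Countable}). The bound on the global dimension cannot be lowered, since a hereditary noetherian ring has Krull dimension at most one \cite{Chatters}.

The earlier results on these questions are positive ones, under additional hypotheses. Krull dimension zero is a symmetric condition by the Hopkins--Levitzki theorem, and Jategaonkar proved that the two dimensions agree for rings which are fully bounded on both sides \cite{Jat74}. The global dimension bounds the Krull dimension for semiprime noetherian PI rings \cite{RSS}, and for fully bounded noetherian algebras over an uncountable field \cite{BW}. Principal right ideal domains of large Krull dimension have been known since \cite{Jat69}, but these are not left noetherian. To our knowledge, both problems were open for rings which are noetherian on both sides.

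The smallest of our examples also shows that the hypothesis of \cite{Jat74} is needed on both sides.

\begin{maintheorem}\label{theorem:Bounded}
There is a noetherian domain which is left fully bounded but not right bounded. It has left Krull dimension one and right Krull dimension two.
\end{maintheorem}

Our starting point is the idea of Berg and van Roosmalen \cite{BvR} to replace an arrow of a quiver by a linearly ordered set, called a \emph{thread}. A thread can make the lattices of subobjects very long at no homological cost, because its finite pieces are hereditary. The threads in \cite{BvR} are locally discrete; arbitrary ones are studied in \cite{PRY}. We use well-ordered threads $W$, inserted into the loop $z$ of a power series ring. Two further steps are needed.

First, an infinite well-ordered thread gives a category which is noetherian on one side only. We therefore write $W$ as a union of finite subthreads $W_0 \subseteq W_1 \subseteq \cdots$ and keep the whole system, instead of passing to its colimit. A representable left module then sees only finitely many of the $W_n$, while a representable right module sees all of $W$. This is done in Section \ref{section:Threads}.

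Second, the result is a ring $B$ of infinite matrices. It has infinitely many orthogonal idempotents, so it is not noetherian. In Section \ref{section:Dense}, we embed a free skew field $K$ into a localization of $B$ so that $\Lambda = K \cap B$ is dense in $B$ on both sides. The domain $\Lambda$ keeps the torsion modules of $B$ but has no nontrivial idempotents. The embedding is given by an explicit formula in $z$, chosen to approximate a given matrix at $z = 0$ and to be the standard embedding at $z = 1$.

Intersecting a field with a prescribed completion is a familiar method in commutative algebra \cite{FR, Heitmann, Olberding}, and letting each element be a unit at almost all of infinitely many places is a device of Hochster \cite{Hochster}. We rely on Cohn's theory of free skew fields \cite{Cohn}. The ordered set which we attach to the system $(W_n)$ is a variant of a construction of Sierpi\'nski; see the lattice sierpinskisations of \cite{CP}.

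\section{Preliminaries}

\subsection{Notations and conventions}
Modules are right modules unless stated otherwise. We write $\bN = \{0,1,2,\ldots\}$. For an element $x$ of a preordered set, we put $\up x = \{y \mid y \geq x\}$ and $\dn x = \{y \mid y \leq x\}$. An \emph{up-set} is a subset $U$ with $\up x \subseteq U$ for all $x \in U$, and \emph{down-sets} are defined dually. Products of ordered sets carry the componentwise order, except for $\bZ \stackrel{\rightarrow}{\times} W$, which is ordered lexicographically.

A prime noetherian ring is \emph{left bounded} if every essential left ideal contains a nonzero two-sided ideal. A noetherian ring is \emph{left fully bounded} if all its prime factor rings are left bounded.

\subsection{Krull dimension}
One puts $\Kdim 0 = -1$. For an ordinal $\alpha$, one has $\Kdim M \leq \alpha$ if, in every descending chain of submodules of $M$, all but finitely many factors have Krull dimension less than $\alpha$. We will use the following standard facts (see \cite[Chapter 6]{MR}).
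\begin{itemize}
\item Every noetherian module has a Krull dimension, and it depends only on the lattice of submodules.
\item For $N \subseteq M$, we have $\Kdim M = \max(\Kdim N, \Kdim M/N)$.
\item A module of Krull dimension $\alpha$ has subquotients of every smaller Krull dimension.
\end{itemize}

\subsection{Free skew fields}
For an infinite set $Y$, let $F$ be the universal skew field of fractions of the free algebra $k\langle Y \rangle$. It contains $k$ in its center, and has cardinality $\max(|k|,|Y|)$. We need the following theorem of Cohn \cite[Section 4.5]{Cohn}.

\begin{theorem}\label{theorem:Cohn}
Let $\varphi: k\langle Y \rangle \to A$ be a ring homomorphism. Assume that every square matrix over $k\langle Y\rangle$ which is invertible over $F$ is sent to an invertible matrix over $A$. Then $\varphi$ extends to a ring homomorphism $F \to A$.
\end{theorem}

\section{Tiled rings}

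\begin{definition}
An \emph{exponent matrix} on a set $Q$ is a function $m: Q \times Q \to \bN \cup \{\infty\}$ such that $m(p,p) = 0$ and $m(p,r) \leq m(p,q) + m(q,r)$ for all $p,q,r \in Q$. Its \emph{covering} is the set $\Qt = Q \times \bZ$ with the preorder
$$(p,i) \leq (q,j) \Longleftrightarrow j - i \geq m(p,q).$$
The \emph{opposite} exponent matrix is $m^\circ(p,q) = m(q,p)$.
\end{definition}

The map $(q,j) \mapsto (q,-j)$ identifies the covering of $m^\circ$ with the opposite of $\Qt$. Coverings of this kind are a standard tool for tiled orders (see for example \cite{WR}).

\begin{construction}\label{construction:Tiled}
Let $m$ be an exponent matrix on an infinite set $Q$, and let $F$ be a skew field with $k$ in its center. Put $O = F[[z]]$ and $L = F((z))$, where $z$ is central. Among the $Q \times Q$ matrices over $L$, with matrix units $e_{pq}$, we consider
$$\OO = \bigoplus_{m(p,q) < \infty} z^{m(p,q)} O\, e_{pq}, \qquad \cA = \bigoplus_{m(p,q) < \infty} L\, e_{pq}.$$
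These are rings without unit. Adjoining the scalar matrices over $F$ gives unital rings
$$B = F \cdot 1 \oplus \OO \quad \subseteq \quad A = F \cdot 1 \oplus \cA.$$
We write $e_p = e_{pp}$, and $e_S = \sum_{p \in S} e_p$ for a finite subset $S \subseteq Q$. Every finite subset of $A$ lies in one of the subrings
$$A_S = F(1-e_S) \times e_S \cA e_S.$$
For $n \geq 1$, the element
$$u_{S,n} = (1 - e_S) + z^n e_S \in B$$
is a central unit of $A_S$. The elements $u_{S,n}$ will be called \emph{denominators}. Finally, we define a right and a left $B$-module by
$$C_p = e_p\OO / z e_p \OO, \qquad C'_p = \OO e_p / z \OO e_p.$$
\end{construction}

Note that $e_p \OO = e_p B$ is a projective $B$-module.

\begin{lemma}\label{lemma:Denominators}
\begin{enumerate}
\item If $S \subseteq S'$ and $n \leq n'$, then $u_{S',n'} \in u_{S,n} B \cap B u_{S,n}$.
\item For every $x \in A$, there is a denominator $u$ with $xu \in B$ and $ux \in B$.
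\item For a denominator $u$, the module $B/uB$ has a finite filtration whose factors are of the form $C_p$. For $u = u_{\{p\},1}$, we have $B/uB \cong C_p$. The same holds for $B/Bu$ and the modules $C'_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is immediate. For the second, choose $S$ with $x \in A_S$, and take $u = u_{S,n}$ with $n$ large. For the third, we have $B = (1-e_S)B \oplus e_S B$ and $u_{S,n}B = (1-e_S)B \oplus z^n e_S B$. Hence $B/u_{S,n}B \cong \bigoplus_{p \in S} e_p\OO / z^n e_p \OO$, which we filter by the powers of $z$. The left-hand version is similar.
\end{proof}

\begin{proposition}\label{proposition:UpSets}
The map $N \mapsto \{(q,j) \mid z^j e_{pq} \in N\}$ is an isomorphism from the lattice of submodules of $e_p\OO$ to the lattice of up-sets of $\Qt$ contained in $\up(p,0)$. The submodule corresponding to $\up(q,j)$ is isomorphic to $e_q \OO$, and $z e_p \OO$ corresponds to $\up(p,1)$.

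Dually, the submodules of the left module $\OO e_p$ correspond to the down-sets contained in $\dn(p,0)$, and $z\OO e_p$ corresponds to $\dn(p,-1)$.
\end{proposition}

\begin{proof}
A submodule $N$ is the direct sum of its components $Ne_q$. Each of these is a right $O$-submodule of $O e_{pq}$, so it is zero or of the form $z^j O e_{pq}$. A family of such components is stable under right multiplication by all $z^{m(q,r)} O e_{qr}$ precisely when the corresponding subset of $\Qt$ is an up-set. The up-set $\up(q,j)$ corresponds to $z^j e_{pq} \OO$, which is the isomorphic image of $e_q\OO$ under left multiplication by $z^j e_{pq}$.

For left modules, use the map $N \mapsto \{(q,-j) \mid z^j e_{qp} \in N\}$.
\end{proof}

The next lemma adapts the staircase resolution of a monomial ideal in two variables.

\begin{lemma}\label{lemma:Staircase}
Assume that the ordered set associated with $\up(p,0)$ embeds, as an ordered set, into a product of two linearly ordered sets, and that any two of its elements have a least upper bound. Then every finitely generated submodule of $e_p \OO$ has projective dimension at most one.
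\end{lemma}

\begin{proof}
Write $P(x)$ for the projective submodule corresponding to $\up x$. A nonzero finitely generated submodule is of the form $P(x_1) + \cdots + P(x_r)$ for an antichain $x_1, \ldots, x_r$. We number the antichain so that the first coordinates increase; the second coordinates then decrease. Put $N_i = P(x_1) + \cdots + P(x_i)$.

An element which lies above $x_{i+1}$ and above some $x_l$ with $l \leq i$ also lies above $x_i$. Hence $N_i \cap P(x_{i+1}) = P(x_i \vee x_{i+1})$, and there are exact sequences
$$0 \to P(x_i \vee x_{i+1}) \to N_i \oplus P(x_{i+1}) \to N_{i+1} \to 0.$$
The statement follows by induction on $i$.
\end{proof}

\section{Dense skew subfields}\label{section:Dense}

In this section, we associate a domain with an exponent matrix $m$ on an infinite set $Q$.

\begin{construction}\label{construction:Embedding}
Let $Y$ be a set of cardinality $\kappa = \max(|k|,|Q|)$. We apply Construction \ref{construction:Tiled} with $F$ the free skew field on $Y$, so that $|F| = \kappa$.

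Consider the triples $(S,n,c)$, where $S \subseteq Q$ is finite, $n \geq 1$, and $c \in e_S \OO e_S$ has all its entries in $F[z]$. There are $\kappa$ such triples, so we may choose a surjection $y \mapsto (S_y, n_y, c_y)$ from $Y$ to the set of triples. We define a homomorphism of $k$-algebras $\varphi: k\langle Y \rangle \to B$ by
\begin{equation}\label{equation:Phi}
\varphi(y) = y(1 - e_{S_y}) + (1 - z^{n_y})\, c_y + z^{n_y} y\, e_{S_y}.
\end{equation}
\end{construction}

\begin{proposition}\label{proposition:Extends}
The map $\varphi$ extends to a ring homomorphism $F \to A$.
\end{proposition}

\begin{proof}
Let $\Theta$ be an $r \times r$ matrix over $k\langle Y \rangle$ which is invertible over $F$. By Theorem \ref{theorem:Cohn}, it suffices to show that $\varphi(\Theta)$ is invertible over $A$. Choose a finite set $S$ containing $S_y$ for every variable $y$ occurring in $\Theta$. Then $\varphi(\Theta)$ lies in
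$$M_r(A_S) \cong M_r(F) \times M_r(e_S \cA e_S).$$
Its first component is $\Theta$. Its second component $\Theta'$ may be viewed as a square matrix of size $r|S|$ over $F[z]$.

Setting $z = 1$ in (\ref{equation:Phi}) gives the scalar matrix $y \cdot 1$. The value of $\Theta'$ at $z = 1$ is thus $\Theta \otimes e_S$, which is invertible over $F$. It follows that $\Theta'$ kills no nonzero column vector over $F[z]$. Indeed, we could divide such a vector by the largest possible power of the central element $z - 1$, and then set $z = 1$. Since $F[z]$ is an Ore domain whose skew field of fractions lies in $L$, we find that $\Theta'$ is invertible in $M_{r|S|}(L)$.

Left multiplication by $\Theta'$ is now an injective endomorphism of the finite-dimensional right $L$-vector space $M_r(e_S \cA e_S)$, and hence it is surjective. So the inverse of $\Theta'$ lies in $M_r(e_S \cA e_S)$.
\end{proof}

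\begin{definition}
Let $K \subseteq A$ be the image of the homomorphism $F \to A$. We put
$$\Lambda = \Lambda(Q,m) = K \cap B.$$
\end{definition}

As $K$ is a skew field, the $k$-algebra $\Lambda$ is a domain. It has cardinality at most $\kappa$ and contains all the elements $\varphi(y)$.

\begin{proposition}\label{proposition:Dense}
Let $u$ be a denominator.
\begin{enumerate}
\item We have $B = \Lambda + uB = \Lambda + Bu$.
\item There is a nonzero $a \in \Lambda$ with $aB = uB$ and $Ba = Bu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $u = u_{S,n}$.
\begin{enumerate}
\item Let $x \in B$. By Lemma \ref{lemma:Denominators}(1), we may enlarge $S$ and assume that $x \in A_S$. Thus $x = \mu(1-e_S) + x'$ with $\mu \in F$ and $x' \in e_S\OO e_S$. Choose $c \in e_S \OO e_S$ with polynomial entries such that $c - x' \in z^n e_S \OO e_S$, and let $y$ be a variable with associated triple $(S,n,c)$. Then
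$$\varphi(y) - x = (y - \mu)(1-e_S) + (c - x') + z^n(y e_S - c).$$
This lies in $F(1-e_S) + z^n e_S \OO e_S$, which is contained in $uB \cap Bu$.

\item Let $y$ be a variable with associated triple $(S, n+1, z^n e_S)$. Then $\varphi(y) = uv = vu$, where
$$v = y(1-e_S) + (1 + zy - z^{n+1}) e_S$$
is a unit of $B$. We take $a = \varphi(y)$. \qedhere
\end{enumerate}
\end{proof}

The following proposition is stated for right modules. Its hypotheses and its proof are left--right symmetric, and we will use it on both sides.

\begin{proposition}\label{proposition:Transfer}
Let $a \in \Lambda$ be nonzero.
\begin{enumerate}
\item The right ideal $aB$ contains a denominator.
\item The natural map $\Lambda/a\Lambda \to B/aB$ is bijective.
\item Every $\Lambda$-submodule of $B/aB$ is a $B$-submodule.
\end{enumerate}
\end{proposition}

\begin{proof}
\begin{enumerate}
\item We have $a^{-1} \in K \subseteq A$. By Lemma \ref{lemma:Denominators}(2), there is a denominator $u$ with $a^{-1}u \in B$.
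\item The map is surjective by the first part and Proposition \ref{proposition:Dense}(1). If $\lambda \in \Lambda \cap aB$, then $a^{-1}\lambda \in K \cap B = \Lambda$, so the map is injective.
\item Let $x, b \in B$. Choose a denominator $u$ with $a^{-1} x u \in B$, and then $\lambda \in \Lambda$ with $b - \lambda \in uB$. We have $xb - x\lambda \in xuB \subseteq aB$. So $b$ acts on the class of $x$ as an element of $\Lambda$ does. \qedhere
\end{enumerate}
\end{proof}

In particular, for every nonzero right ideal $I$ of $\Lambda$, the $\Lambda$-module $\Lambda/I$ is the restriction of a quotient of some $B$-module $B/uB$, and it has the same submodules over both rings.

\begin{corollary}\label{corollary:Support}
If a right $B$-module $N$ is annihilated by a nonzero element of $\Lambda$, then it is annihilated by a denominator, and $Ne_q = 0$ for all but finitely many $q \in Q$.
\end{corollary}

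\begin{proof}
By Proposition \ref{proposition:Transfer}(1), we have $N u_{S,n} = 0$ for some $S$ and $n$. For $q \notin S$, we have $e_q = u_{S,n} e_q$.
\end{proof}

\begin{lemma}\label{lemma:Flat}
The ring $\Lambda$ is a left and right Ore domain with skew field of fractions $K$, and $B$ is flat as a right $\Lambda$-module.
\end{lemma}

\begin{proof}
Let $x \in K$. By Lemma \ref{lemma:Denominators}(2) and Proposition \ref{proposition:Dense}(2), there is a nonzero $a \in \Lambda$ such that $xa$ and $ax$ lie in $B$, and hence in $\Lambda$. This proves the first claim.

For nonzero $a \in \Lambda$, the left-hand version of Proposition \ref{proposition:Transfer}(2) says that $\Lambda + Ba = B$ and $\Lambda \cap Ba = \Lambda a$. Since $a$ is a unit of $A$, right multiplication by $a$ is bijective on $B/\Lambda$. So $B/\Lambda$ is a right $K$-vector space, and is therefore flat over $\Lambda$. It follows that $B$ is flat as well.
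\end{proof}

We can now read off the properties of $\Lambda$ from the exponent matrix.

\begin{theorem}\label{theorem:Dimensions}
Assume that $C_p$ and $C'_p$ are noetherian $B$-modules for all $p \in Q$.
\begin{enumerate}
\item The domain $\Lambda$ is noetherian, and
$$\rKdim \Lambda = \sup_{p \in Q}\, (\Kdim C_p + 1), \qquad \lKdim \Lambda = \sup_{p \in Q}\, (\Kdim C'_p + 1).$$
\item If the hypothesis of Lemma \ref{lemma:Staircase} holds for all $p \in Q$, then $\gldim \Lambda \leq 2$.
\item If for every $p \in Q$ there are infinitely many $q \in Q$ with $m(p,q) = m(q,p) = 0$, then $\Lambda$ is simple.
\end{enumerate}
\end{theorem}

\begin{proof}
\begin{enumerate}
\item By symmetry, it suffices to treat right modules. Put $\alpha = \sup_p (\Kdim C_p + 1)$. For nonzero $a \in \Lambda$, Proposition \ref{proposition:Transfer} and Lemma \ref{lemma:Denominators}(3) show that $\Lambda/a\Lambda$ is noetherian of Krull dimension less than $\alpha$.

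Every nonzero right ideal contains some nonzero $a\Lambda$, and is therefore finitely generated. In a descending chain of right ideals, all factors but at most one are zero or subquotients of some $\Lambda/a\Lambda$ with $a \neq 0$. Hence $\rKdim \Lambda \leq \alpha$.

Conversely, let $p \in Q$. By Proposition \ref{proposition:Dense}(2), there is a nonzero $a \in \Lambda$ with $\Lambda/a\Lambda \cong B/aB \cong C_p$. All factors of the chain $\Lambda \supset a\Lambda \supset a^2\Lambda \supset \cdots$ are isomorphic to $C_p$, so $\rKdim \Lambda > \Kdim C_p$.

\item Let $I$ be a nonzero right ideal. As a $B$-module, $\Lambda/I$ has a finite filtration with factors $e_p\OO/N$, where $z e_p \OO \subseteq N$. Since $C_p$ is noetherian, $N$ is finitely generated. Lemma \ref{lemma:Staircase} now shows that $\Lambda/I$ has a projective resolution of length at most two over $B$.

By Lemma \ref{lemma:Flat}, this is a flat resolution over $\Lambda$. As $\Lambda$ is noetherian, $\Lambda/I$ has projective dimension at most two over $\Lambda$. The claim follows, since the global dimension can be computed on cyclic modules and is left--right symmetric for noetherian rings \cite{Auslander}.

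\item Let $I$ be a nonzero two-sided ideal, and view $N = \Lambda/I$ as a right $B$-module. By Corollary \ref{corollary:Support}, we have $Nu_{S,n} = 0$ for some denominator, and $Ne_q = 0$ for almost all $q$. For any $p \in Q$, we can choose such a $q$ with $e_{pq}, e_{qp} \in B$. Then $e_p = e_{pq} e_q e_{qp}$ annihilates $N$. Hence $Ne_S = 0$, so that $u_{S,n}$ acts on $N$ as the identity. We conclude that $N = 0$. \qedhere
\end{enumerate}
\end{proof}

\section{Threads}\label{section:Threads}

It remains to find exponent matrices for which the modules $C_p$ are long and the modules $C'_p$ are short. We begin with the direct analog of the construction in \cite{BvR}.

\begin{example}\label{example:Loop}
We regard $O = F[[z]]$ as the completed path algebra of a loop $z$. Replacing this loop by a linearly ordered set $W$ gives the exponent matrix
$$m_W(w,w') = \begin{cases} 0 & \text{if } w \leq w', \\ 1 & \text{if } w > w'. \end{cases}$$
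Its covering is the linearly ordered set $\bZ \stackrel{\rightarrow}{\times} W$. If $W$ is infinite and well-ordered, then Proposition \ref{proposition:UpSets} shows that the modules $C_w$ are noetherian and that the modules $C'_w$ are not. So Theorem \ref{theorem:Dimensions} does not apply.
\end{example}

\begin{construction}\label{construction:Threads}
Let $\gamma$ be a countable ordinal, and let $W$ be the well-ordered set $\omega^\gamma$ (ordinal exponentiation). Choose nonempty finite subsets $W_0 \subseteq W_1 \subseteq \cdots$ with union $W$. On the set
$$Q_\gamma = \{(n,w) \mid n \in \bN,\ w \in W_n\},$$
we define an exponent matrix by
$$m\big((n,w),(n',w')\big) = \begin{cases} m_W(w,w') & \text{if } n \leq n', \\ \infty & \text{if } n > n'. \end{cases}$$
\end{construction}

\begin{remark}
This is a linear version of the category $\int_{\bN} W_n$ used in \cite[Section 2.4]{BvR} to build a 2-colimit. Inverting the transition maps $(n,w) \to (n+1,w)$ would give back the threaded loop of Example \ref{example:Loop}. We do not invert them.
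\end{remark}

Put $T = \bZ \stackrel{\rightarrow}{\times} W$ and $T_n = \bZ \times W_n \subseteq T$, and let $s: T \to T$ be the shift $(i,w) \mapsto (i+1,w)$. Unwinding the definitions, the covering of $Q_\gamma$ is the ordered set
$$\Qt_\gamma = \{(n,\tau) \mid \tau \in T_n\} \subseteq \bN \times T.$$
If $(p,0)$ corresponds to $(n,\tau)$, then $(p,\pm 1)$ corresponds to $(n, s^{\pm 1}\tau)$.

\begin{lemma}\label{lemma:Lattice}
The ordered set $\Qt_\gamma$ is a lattice.
\end{lemma}

\begin{proof}
Let $(n,\tau)$ and $(n',\tau')$ be elements with $n \leq n'$. Their least upper bound is $(n', \max(\tau,\tau'))$. Since $W_n$ is finite and nonempty, there is a largest $\sigma \in T_n$ with $\sigma \leq \min(\tau,\tau')$. The greatest lower bound is $(n,\sigma)$.
\end{proof}

\begin{proposition}\label{proposition:Threads}
For every $p \in Q_\gamma$,
\begin{enumerate}
\item the left module $C'_p$ is nonzero and has finite length, and
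\item the right module $C_p$ is noetherian of Krull dimension $1 + \gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(n,\tau) \in \Qt_\gamma$ correspond to $(p,0)$. We use Proposition \ref{proposition:UpSets} throughout.

The submodules of $C'_p$ correspond to the down-sets of
$$\dn(n,\tau) \setminus \dn(n,s^{-1}\tau) = \{(n',\tau') \in \Qt_\gamma \mid n' \leq n,\ s^{-1}\tau < \tau' \leq \tau\}.$$
This set is nonempty, and it is finite because $W_n$ is. This proves the first statement.

The submodules of $C_p$ correspond to the up-sets of
$$D = \{(n',\tau') \in \Qt_\gamma \mid n' \geq n,\ \tau \leq \tau' < s\tau\}.$$
The interval $J = [\tau, s\tau[$ of $T$ consists of a nonempty final segment of $W$ followed by a proper initial segment of $W$. It is thus well-ordered, of some type $\lambda$ with $\omega^\gamma \leq \lambda < \omega^{\gamma+1}$. Being a subset of the product $\bN \times J$ of two well-ordered sets, $D$ has no infinite antichains and no infinite strictly descending chains. Hence every up-set of $D$ is a finite union of sets $\up x$, and $C_p$ is noetherian.

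To compute the Krull dimension, we identify up-sets of $D$ with submodules of $C_p$. For $\tau \leq \sigma \leq s\tau$, put
$$U_\sigma = \{(n',\tau') \in D \mid \tau' \geq \sigma\}.$$
Thus $U_\tau = D$ and $U_{s\tau} = \emptyset$. Note that each $\sigma \in J$ occurs as the second coordinate of infinitely many elements of $D$.

For a nonempty up-set $V \subseteq D$, let $\mu(V)$ be the smallest second coordinate of an element of $V$, and put $\mu(\emptyset) = s\tau$. Then $V \subseteq U_{\mu(V)}$, and
\begin{equation}\label{equation:Finite}
U_{\mu(V)} / V \text{ has finite length.}
\end{equation}
Indeed, if $(n_0, \mu(V)) \in V$, then every element of $U_{\mu(V)} \setminus V$ has its first coordinate below $n_0$ and its second coordinate in the finite set $J \cap T_{n_0}$.

We prove the following claim by induction on $\delta$. Applied to $\sigma = \tau$ and $\sigma' = s\tau$, it completes the proof.

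\smallskip
\emph{If $\tau \leq \sigma < \sigma' \leq s\tau$ and the interval $[\sigma,\sigma'[$ has type $\lambda'$ with $\omega^\delta \leq \lambda' < \omega^{\delta+1}$, then $\Kdim U_\sigma/U_{\sigma'} = 1 + \delta$.}
\smallskip

For the upper bound, let $V_0 \supseteq V_1 \supseteq \cdots$ be up-sets between $U_\sigma$ and $U_{\sigma'}$, and put $\mu_j = \mu(V_j)$. Then $\sigma \leq \mu_0 \leq \mu_1 \leq \cdots \leq \sigma'$. Since $\lambda' < \omega^\delta \cdot \omega$, all but finitely many of the intervals $[\mu_j, \mu_{j+1}[$ have type less than $\omega^\delta$. For such $j$, the module $U_{\mu_j}/U_{\mu_{j+1}}$ is zero or, by induction, has Krull dimension less than $1+\delta$. By (\ref{equation:Finite}), the module $U_{\mu_j}/V_{j+1}$ also has Krull dimension less than $1+\delta$, and hence so does its submodule $V_j/V_{j+1}$. This gives $\Kdim U_\sigma/U_{\sigma'} \leq 1+\delta$.

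For the lower bound, assume first that $\delta = 0$. Removing the infinitely many elements $(n',\sigma)$ from $U_\sigma$ one at a time, in increasing order, gives an infinite descending chain. So $U_\sigma/U_{\sigma'}$ is not artinian.

Now let $\delta > 0$. For every $\delta' < \delta$, the interval $[\sigma,\sigma'[$ starts with infinitely many consecutive intervals of type $\omega^{\delta'}$. By induction, these give an infinite descending chain whose factors have Krull dimension $1+\delta'$. Hence $\Kdim U_\sigma/U_{\sigma'} > 1 + \delta'$ for all $\delta' < \delta$, so that $\Kdim U_\sigma/U_{\sigma'} \geq 1+\delta$.
\end{proof}

\section{Noetherian domains}\label{section:Domains}

We now combine the two previous sections.

\begin{proof}[Proof of Theorem \ref{theorem:Main}]
Let $Q'$ be the disjoint union of the following sets with exponent matrices, where we put $m = \infty$ between different components:
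\begin{itemize}
\item a single point,
\item $Q_\gamma$, for every $\gamma$ with $1 + \gamma < \alpha$,
\item $Q_\gamma$ with the opposite exponent matrix, for every $\gamma$ with $1+\gamma < \beta$.
\end{itemize}
All these $\gamma$ are countable because $\alpha, \beta \leq \omega_1$. Let $Q = Q' \times \bN$, with $m((p,i),(q,j)) = m(p,q)$, and let $\Lambda = \Lambda(Q,m)$.

The ordered set associated with the preordered set $\Qt$ is the covering of $Q'$. It is a disjoint union of a copy of $\bZ$, of lattices $\Qt_\gamma$, and of opposites of such lattices (Lemma \ref{lemma:Lattice}). Each component embeds into a product of two linearly ordered sets, so the hypothesis of Lemma \ref{lemma:Staircase} holds for all $p \in Q$.

By Propositions \ref{proposition:UpSets} and \ref{proposition:Threads}, all modules $C_p$ and $C'_p$ are noetherian. For the three kinds of components, the pair $(\Kdim C_p, \Kdim C'_p)$ is
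$$(0,0), \qquad (1+\gamma, 0), \qquad (0, 1+\gamma),$$
respectively. Every nonzero ordinal is of the form $1+\gamma$. Hence $\Kdim C_p$ takes exactly the values less than $\alpha$, and $\Kdim C'_p$ takes exactly the values less than $\beta$.

Theorem \ref{theorem:Dimensions} now shows that $\Lambda$ is a noetherian domain with $\rKdim \Lambda = \alpha$, $\lKdim \Lambda = \beta$, and $\gldim \Lambda \leq 2$. The factor $\bN$ in $Q$ ensures that the third part of that theorem applies, so $\Lambda$ is simple. If $k$, $\alpha$, and $\beta$ are countable, then so are $Q$ and $\Lambda$.
\end{proof}

\begin{corollary}\label{corollary:Countable}
A pair of ordinals $(\alpha,\beta)$ is of the form $(\rKdim R, \lKdim R)$ for a countable noetherian ring $R$ if and only if $\alpha$ and $\beta$ are countable and are either both zero or both nonzero.
\end{corollary}

\begin{proof}
Such pairs are realized by a countable field or by Theorem \ref{theorem:Main}. Conversely, a noetherian ring which is artinian on one side is artinian on the other. A countable noetherian ring has only countably many right ideals, and every ordinal below $\rKdim R$ is the Krull dimension of a quotient of two of them. So $\rKdim R$ is countable, and likewise $\lKdim R$.
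\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:Bounded}]
Take $Q = Q_0$. Thus $Q = \bN$, and $\OO$ consists of the upper triangular matrices over $O$ with finitely many nonzero entries. By Proposition \ref{proposition:Threads} and Theorem \ref{theorem:Dimensions}, the domain $\Lambda = \Lambda(Q,m)$ is noetherian with $\lKdim \Lambda = 1$ and $\rKdim \Lambda = 2$.

Let $I$ be a nonzero left ideal. Then $\Lambda/I$ is a quotient of some $B/Bu_{S,n} \cong \OO e_S / z^n \OO e_S$. The matrices in $\OO e_S$ are supported on a finite set $S'$ of rows, so $u_{S',n}$ annihilates this module. By Proposition \ref{proposition:Dense}(2), so does a nonzero element of $\Lambda$. The annihilator of $\Lambda/I$ is thus a nonzero two-sided ideal contained in $I$, and $\Lambda$ is left bounded. Moreover, $\Lambda/I$ has finite length, so every other prime factor ring of $\Lambda$ is simple artinian. Hence $\Lambda$ is left fully bounded.

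On the other side, choose a nonzero $a \in \Lambda$ with $\Lambda/a\Lambda \cong C_0$. We have $C_0 e_q \neq 0$ for all $q \in \bN$, so $C_0$ is a faithful $\Lambda$-module by Corollary \ref{corollary:Support}. Thus the essential right ideal $a\Lambda$ contains no nonzero two-sided ideal.
\end{proof}

\begin{example}
Take $\gamma = 1$ and $W_n = \{0,\ldots,n\}$, so that $Q_1 = \{(n,w) \mid 0 \leq w \leq n\}$. The noetherian domain $\Lambda(Q_1,m)$ has left Krull dimension one, global dimension two, and right Krull dimension three. It answers both questions of the introduction at once.
\end{example}

\begin{remark}
By Lemma \ref{lemma:Flat}, the skew field of fractions of each of our domains is free on infinitely many generators. So none of them is a finitely generated $k$-algebra, and our results leave both questions open for finitely generated noetherian algebras. We also do not determine which pairs of Krull dimensions occur beyond $\omega_1$.
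\end{remark}

\end{document}
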